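\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\inj}[1]{\lVert #1\rVert_{\mathcal I}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}

\title{A Khintchine Inequality for Gaussian Tensors of Odd Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

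\begin{document}
\maketitle

\begin{abstract}
We prove that every centered Gaussian tensor of order $r$ and dimension $d$, with arbitrary covariance, has expected Euclidean injective norm at most
$C_r\sqrt{\log d}\;\sigma_1^{2/r}(\sqrt d\,\sigma_0)^{1-2/r}$,
where $\sigma_0$ and $\sigma_1$ are the tensor analogues of the weak and strong standard deviations of a random matrix. For $r=2$ this is the noncommutative Khintchine inequality. It follows that the type-2 constant of the injective norm is at most $C_r d^{1/2-1/r}\sqrt{\log d}$, which proves the Euclidean case of a conjecture of Bandeira, Gopi, Jiang, Lucca and Rothvoss. At order three the exponent drops from $1/3$ to $1/6$.

The difficulty lies in odd orders, where a tensor has no balanced flattening. Our main tool is a correction of the Gaussian series, found by Hilbert space duality. It takes over the role that hypergraph decompositions play in lower bounds for locally decodable codes.
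\end{abstract}

\tableofcontents

\section{Introduction}

Let $d,r\ge2$ and let $T\in(\R^d)^{\otimes r}$ be a centered Gaussian tensor whose entries may be correlated in any way. We write it as a series
\begin{equation}\label{eq:series}
T=\sum_{j=1}^n g_jT_j
\end{equation}
with deterministic tensors $T_j$ and independent standard Gaussians $g_j$. This paper concerns its \emph{Euclidean injective norm}
\[
\inj{T}=\sup_{x_1,\dots,x_r\in\B}T[x_1,\dots,x_r],
\]
where $\B$ is the Euclidean unit ball of $\R^d$.

For matrices the expected norm is known up to a logarithm. The noncommutative Khintchine inequality \cite{LPP91} gives
\begin{equation}\label{eq:nck}
\sigma_1\lesssim\E\inj{T}\lesssim\sqrt{\log d}\;\sigma_1 ,
\end{equation}
where $\sigma_1^2$ is the larger of the operator norms of $\sum_jT_jT_j^{\mathsf T}$ and $\sum_jT_j^{\mathsf T}T_j$.

Bandeira, Gopi, Jiang, Lucca and Rothvoss \cite{BGJ24} sought an analogue of \eqref{eq:nck} for higher orders and for all $\ell_p$ injective norms. They obtained a general bound by a volumetric argument, which for $p=2$ is close to earlier work of Lata{\l}a \cite{Lat06}. Aden-Ali \cite{Ade25} later removed its logarithmic factor. These bounds determine the type-2 constant of the norm when $p\ge2r$. For $p=2$ they give $d^{1/2-1/(2r)}$, which is a power of $d$ even for matrices. Conjecture~5.4 of \cite{BGJ24} predicts that the type-2 constant is at most
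\begin{equation}\label{eq:conj}
d^{\frac12-\frac1{\max\{p,r\}}}
\end{equation}
up to logarithms. It also raises the stronger possibility $d^{1/2-1/p}$, which is restated in \cite[Conjecture 16]{BDL26}.

More is known for special models. Tensors with independent entries are treated in \cite{Boe24,DW26}. For adjacency tensors of hypergraph matchings, evaluated on the Boolean cube, the exponent $1/2-1/r$ underlies the lower bounds for locally decodable codes in \cite{KW04,AGKM23,BHKL24,JM24}. For odd $r$, the arguments that reach this exponent sort hyperedges according to their degrees. That step has no evident counterpart for a general tensor, since deleting entries can increase the injective norm.

\subsection{Main Results}

We prove \eqref{eq:conj} for $p=2$ and every order. No symmetry or sparsity is assumed.

\begin{defn}[Type-2 constant]
Let $\cC_r(d)$ be the least constant such that, for all $n$ and all $T_1,\dots,T_n\in(\R^d)^{\otimes r}$,
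\[
\E\Big\lVert\sum_{j=1}^n\eps_jT_j\Big\rVert_{\mathcal I}^2\le\cC_r(d)^2\sum_{j=1}^n\inj{T_j}^2 ,
\]
where the $\eps_j$ are independent uniform signs.
\end{defn}

\begin{thm}\label{thm:type}
For all $d,r\ge2$,
\[
\cC_r(d)\lesssim_r d^{\frac12-\frac1r}\sqrt{\log d}.
\]
\end{thm}

As for matrices, the sum of squared norms can be replaced by finer parameters. For $S\subseteq[r]$, let $\partial_ST_j(x)$ be the tensor of order $|S|$ obtained by inserting $x_l$ in every slot $l\notin S$ and leaving the slots in $S$ open.

\begin{defn}[Variance parameters]
For $0\le q\le r$, let
\[
\sigma_q^2=\max_{|S|=q}\ \sup_{x\in\B^r}\ \sum_{j=1}^n\nrm{\partial_ST_j(x)}^2 ,
\]
where $\nrm{\cdot}$ is the Frobenius norm.
\end{defn}

For symmetric tensors these are the parameters of \cite{BGJ24} at $p=2$; see Lemma~3.1 there. One always has $\sigma_0\le\sigma_1\le\sqrt d\,\sigma_0$.

\begin{thm}[Main Theorem]\label{thm:main}
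For every Gaussian tensor \eqref{eq:series} and every integer $1\le k\le d$,
\begin{equation}\label{eq:tradeoff}
\E\inj{T}\lesssim_r\sqrt{\log d}\,\Big(\sqrt k\,\sigma_0+(d/k)^{\frac{r-2}4}\sigma_1\Big).
\end{equation}
Consequently,
\begin{equation}\label{eq:main}
\E\inj{T}\lesssim_r\sqrt{\log d}\;\sigma_1^{\frac2r}\big(\sqrt d\,\sigma_0\big)^{1-\frac2r}.
\end{equation}
\end{thm}

Inequality \eqref{eq:main} interpolates between the lower bound $\sigma_1$ and the classical net bound $\sqrt d\,\sigma_0$. In the same terms, the results of \cite{BGJ24,Ade25} give $\sigma_1^{1/r}(\sqrt d\,\sigma_0)^{1-1/r}$. We double the exponent of $\sigma_1$, and so recover \eqref{eq:nck} at $r=2$.

For order three, the dimension can be confined to the logarithm.

\begin{thm}\label{thm:three}
If $r=3$, then
\[
\E\inj{T}\lesssim\sqrt{\log d}\,\Big(\sigma_1+(\sigma_0\sigma_1\sigma_2)^{\frac13}\Big).
\]
\end{thm}

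The bound of \cite{Ade25} in this case is $\sigma_1+(\sigma_0\sigma_2)^{1/2}+(\sigma_0^2\sigma_3)^{1/3}$. The logarithm in Theorem~\ref{thm:three} is needed, as $T=\sum_{j\le d}g_je_j^{\otimes3}$ shows.

The even case of Theorem~\ref{thm:main} follows in a few lines from Proposition~\ref{prop:lift}, which adapts a known matrix lift. The substance of the paper is the odd case. Padding an odd tensor with a dummy slot would give only the exponent $1/2-1/(r+1)$. We do not prove \eqref{eq:conj} for $p>2$, and we do not decide whether $\cC_r(d)$ grows polynomially; see Section~\ref{sec:open}.

\subsection{Notation and Terminology}

The symbol $\nrm{\cdot}$ denotes the Euclidean norm of a vector, a tensor or a finite family of tensors. A subscript on $\lesssim$ lists the parameters on which the implied constant may depend. For $h\in\R^n$ we put $T^h=\sum_jh_jT_j$.

A function $f(v_1,\dots,v_N)$ of vector variables is \emph{multi-affine} if it is affine in each $v_l$ separately. For $S\subseteq[N]$, the tensor $\partial_Sf(v)$ collects the mixed partial derivatives that differentiate once in each variable of $S$. It does not depend on those variables, and $\partial_\emptyset f=f$. For multilinear forms this agrees with the notation above. Once an integer $k\ge1$ is fixed, we write
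\[
D_S=k^{-|S|/2}\,\partial_S .
\]
On multi-affine functions, $D_SD_U$ equals $D_{S\cup U}$ if $S\cap U=\emptyset$, and vanishes otherwise. A \emph{splitting} of the variables is a partition $[N]=X\sqcup Y$ into two \emph{sides}. We denote by $\cS$ the family of all sets contained in one side, including the empty set.

\subsection{Overview of Techniques}

The proof has three steps.

\emph{Lifting.} For multi-affine functions $f_j$, we bound $\sum_jg_jf_j(v)$ uniformly by about $\sqrt{kV(v)}$, where
\[
V(v)=\sum_j\sum_{S\in\cS}\nrm{D_Sf_j(v)}^2 .
\]
The Gaussian smoothing of \cite{Ade25} leads to the same expression, with a sum over all sets $S$. We restrict the sum to $\cS$ by letting the tensors act on $k$-th symmetric powers. This lift is a form of the Kikuchi matrices of \cite{WEM19} and the bosonic Hamiltonians of \cite{Has20}. Related constructions appear in \cite{KW04,BGL17}. We use it through a variance bound at the lifted vector itself, so no rows have to be pruned.

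\emph{Squaring.} For odd $r$ we eliminate the last slot by taking a Euclidean norm, and we decouple the resulting square. This produces a form of even order $2(r-1)$ that involves two independent copies $T^u$ and $T^h$. It is a Gaussian version of the Cauchy--Schwarz trick \cite{CGL07} and of the random splitting of summands in \cite{AGKM23}.

\emph{Correcting.} The variance of the squared form involves derivatives of $T^h$ at a point that may depend on $h$. They can be much larger there than at a fixed point. For hypergraphs the analogous problem is caused by heavy subsets, and is handled by decomposition \cite{GKM22,AGKM23,BHKL24,JM24}. We instead subtract from $T^h$ a correction with a short coefficient vector $\eta$, chosen separately at each point. It brings all the relevant derivatives back to their typical size at once. We then treat $\eta$ as additional variables in the lift. This step, Lemma~\ref{lem:correct}, is the main new ingredient.

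\subsection{Warm-Up: Tensors of Order Three}

The following outline ignores logarithms and is not used later. Take $r=3$ and $\inj{T_j}\le1$, and let $L=\E\inj T$. Any splitting of three slots has a side with at least two. Direct lifting therefore gives $V\lesssim n+nd/k^2$, and the choice $k=\sqrt d$ yields $L\lesssim d^{1/4}\sqrt n$.

After squaring and decoupling we have to bound
\[
\sum_iu_i\,\big\langle T_i[x,y,\cdot],\,T^h[x',y',\cdot]\big\rangle ,
\]
with sides $\{x,x'\}$ and $\{y,y'\}$. The terms of $V$ with at most one open slot are at most of order $nL^2$. The term with $x$ and $x'$ open is at most $k^{-2}n\nrm{T^h[\cdot,y',\cdot]}^2$, and the remaining one is similar. The supremum over $y'$ of $\nrm{T^h[\cdot,y',\cdot]}$ is the norm of a $d^2\times d$ Gaussian matrix, so it is about $\sqrt{nd}$ at most, by \eqref{eq:nck}. Hence
\[
L^2\lesssim\sqrt k\,\big(\sqrt n\,L+n\sqrt d/k\big),
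\]
and $k=d^{1/3}$ gives $L\lesssim d^{1/6}\sqrt n$.

At order $2m+1$ the same outline requires the supremum of $\nrm{T^h[x_1,\dots,x_m,\cdot,\dots,\cdot]}$. This is an injective norm of order $m+1$. For $m\ge2$, estimating it by induction loses a power of $d$, and the loss survives in the final bound. The correction lets us avoid this supremum.

\section{Applications of Our Results}

\subsection{Sampling, Sign Patterns and Cotype}

Let $\nrm{\cdot}_*$ be the tensor nuclear norm, which is dual to $\inj{\cdot}$.

\begin{cor}\label{cor:apps}
Put $\Gamma=d^{1-2/r}\log d$.
\begin{enumerate}
\item If $A,A_1,\dots,A_n$ are i.i.d.\ random tensors with $\inj A\le1$ almost surely, then
\[
\E\Big\lVert\frac1n\sum_jA_j-\E A\Big\rVert_{\mathcal I}\lesssim_r\sqrt{\Gamma/n}.
\]
\item Let $\inj{T_j}\le1$ and $\delta>0$. Suppose that for every $s\in\{\pm1\}^n$ there is $x\in\B^r$ with $\sum_js_jT_j[x_1,\dots,x_r]\ge\delta n$. Then $n\lesssim_r\Gamma/\delta^2$.
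\item All tensors $M_1,\dots,M_n$ satisfy $\sum_j\nrm{M_j}_*^2\lesssim_r\Gamma\,\E\nrm{\sum_j\eps_jM_j}_*^2$.
\end{enumerate}
\end{cor}

Thus about $d^{1/3}$ samples suffice to estimate the mean of a bounded random 3-tensor in injective norm. The earlier type bounds give $d^{2/3}$. The second statement is a Euclidean counterpart of the lower bounds for locally decodable codes, and it allows dense, signed decoders. The third bounds the cotype-2 constant of the projective tensor power of $\ell_2^d$. The relation between cotype and codes is studied in \cite{BNR12}.

\begin{proof}
The first statement follows from symmetrization and Theorem~\ref{thm:type}. In the second, the hypothesis gives $\delta n\le\cC_r(d)\sqrt n$. For the third, choose $T_j$ with $\inj{T_j}=\nrm{M_j}_*$ and $\ip{T_j}{M_j}=\nrm{M_j}_*^2$. Then
\[
\sum_j\nrm{M_j}_*^2=\E\Big\langle\sum_j\eps_jT_j,\sum_j\eps_jM_j\Big\rangle
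\le\cC_r(d)\Big(\sum_j\nrm{M_j}_*^2\Big)^{1/2}\Big(\E\Big\lVert\sum_j\eps_jM_j\Big\rVert_*^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Matching Tensors}

\begin{cor}
Let $E$ be a 3-uniform hypergraph on $[d]$ of maximum degree $\Delta\ge1$, in which two edges share at most one vertex. Partition $E$ into matchings, and let $T_1,\dots,T_n$ be their adjacency tensors. Then
\[
\E\Big\lVert\sum_jg_jT_j\Big\rVert_{\mathcal I}\lesssim\Delta^{1/6}\sqrt{\log d}.
\]
\end{cor}

The bounds of \cite{BGJ24,Ade25} are at least of order $|E|^{1/6}$ here, because $\sigma_0\ge1$ and $\sigma_3^2=6|E|$.

\begin{proof}
Each coordinate of $T_j[x,y,\cdot]$ is a sum of at most two products $x_ay_b$. Each ordered pair $(a,b)$ occurs at most once over all $j$ and all coordinates. Hence $\sigma_0^2\le\sigma_1^2\le2$. Similarly, $\sum_j\nrm{T_j[x,\cdot,\cdot]}^2=2\sum_a\deg(a)x_a^2$, so $\sigma_2^2\le2\Delta$. Apply Theorem~\ref{thm:three}.
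\end{proof}

\section{Preliminaries}

\subsection{Variance Parameters}

The parameters $\sigma_q$ depend only on the covariance of $T$. In the proofs of Theorems~\ref{thm:main} and~\ref{thm:three} we may therefore assume that $n\le d^r$. We may also assume that $\sigma_0>0$.

\begin{lemma}\label{lem:basic}
For $0\le q<r$ we have $\sigma_q\le\sigma_{q+1}\le\sqrt d\,\sigma_q$. Moreover $\sigma_1^2\le\sum_j\inj{T_j}^2$, and every $A\in(\R^d)^{\otimes q}$ with $q\ge1$ satisfies $\nrm A^2\le d^{q-1}\inj A^2$.
\end{lemma}

\begin{proof}
Filling an open slot with a vector of $\B$ does not increase the Frobenius norm. Opening a slot amounts to summing the squared norms over the $d$ basis vectors placed in it. This proves the first claim. If all slots but one are filled with vectors of $\B$, the resulting vector has norm at most the injective norm. This gives the second claim, and also the third, since $A$ consists of $d^{q-1}$ such vectors.
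\end{proof}

\subsection{Gaussian and Matrix Inequalities}

The map $h\mapsto\inj{T^h}$ is $\sigma_0$-Lipschitz. The Gaussian Poincar\'e inequality therefore gives
\begin{equation}\label{eq:poincare}
\operatorname{Var}\inj T\le\sigma_0^2 .
\end{equation}
The only other external result we use is a consequence of Lieb's concavity theorem.

\begin{fact}[{\cite[Lemma 3.4]{Tro12}}]
If $Z_1,\dots,Z_n$ are independent random symmetric matrices with finite exponential moments, then $\E\Tr\exp(\sum_jZ_j)\le\Tr\exp(\sum_j\log\E e^{Z_j})$.
\end{fact}

For a fixed symmetric matrix $H$, diagonalization shows that $\E e^{g_1H-H^2/2}=I$. Hence all symmetric $M\times M$ matrices $H_1,\dots,H_n$ and all $t>0$ satisfy
\begin{equation}\label{eq:lieb}
\E\Tr\exp\Big(t\sum_jg_jH_j-\frac{t^2}2\sum_jH_j^2\Big)\le M .
\end{equation}

\section{Proof of Main Results}

Section~\ref{sec:lift} proves the lifting inequality and settles even orders. Section~\ref{sec:correct} constructs the correction, and Section~\ref{sec:odd} uses it for odd orders. The theorems are deduced in Section~\ref{sec:finish}.

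\subsection{The Lifting Inequality}\label{sec:lift}

\begin{prop}[Lifting]\label{prop:lift}
Let $f_1,\dots,f_n$ be real multi-affine functions of $v_1,\dots,v_N$, where $v_l\in\R^{d_l}$, $d_l\le\bar d$ and $\bar d\ge2$. Fix a splitting $X\sqcup Y$ and an integer $k\ge1$, and put
\[
V(v)=\sum_{j=1}^n\sum_{S\in\cS}\nrm{D_Sf_j(v)}^2 .
\]
Let $K$ be a nonempty subset of the product of the unit balls, and suppose that $V\le\nu^2$ on $K$ for some $\nu>0$. Then
\[
\sup_{v\in K}\sum_jg_jf_j(v)\le C_N\,\nu\sqrt{k\log\bar d}
\]
holds in expectation, and also with probability at least $0.99$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to multilinear forms on unit spheres.} For $\nrm{v_l}\le1$, define the unit vector
\[
\hat v_l=2^{-1/2}\big(v_l,\,1,\,\sqrt{1-\nrm{v_l}^2}\big)\in\R^{d_l+2}.
\]
Homogenizing $f_j$ gives a multilinear form $\hat f_j$ that ignores the last coordinate of each variable and satisfies $\hat f_j(\hat v)=f_j(v)$. Apart from zeros, $\partial_S\hat f_j(\hat v)$ consists of the blocks
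\[
2^{|S|/2}\prod_{l\in S\setminus U}(1-v_l\cdot\partial_l)\ \partial_Uf_j(v),\qquad U\subseteq S .
\]
Expanding the product shows that $\nrm{\partial_S\hat f_j(\hat v)}\lesssim_N\sum_{U\subseteq S}\nrm{\partial_Uf_j(v)}$. The family $\cS$ is closed under taking subsets, and $k^{-|S|}\le k^{-|U|}$ for $U\subseteq S$. So $V$ increases by at most a factor depending on $N$, and $\bar d$ increases by two. We may thus assume that the $f_j$ are multilinear and that every point of $K$ consists of unit vectors.

\emph{Step 2: the lift.} Put $\cH_X=\bigotimes_{l\in X}\R^{d_l}$ and $v_X=\bigotimes_{l\in X}v_l$. Let $\Pi_X$ be the orthogonal projection on $\cH_X^{\otimes k}$ that symmetrizes the $k$ copies of $\R^{d_l}$, separately for each $l\in X$. Use the same notation for $Y$. Let $\Phi_j:\cH_Y\to\cH_X$ be the flattening determined by $\ip{v_X}{\Phi_jv_Y}=f_j(v)$. Define
\[
A_j=(\Pi_X\otimes I)(I\otimes\Phi_j\otimes I)(I\otimes\Pi_Y):\ \cH_X^{\otimes(k-1)}\otimes\cH_Y^{\otimes k}\longrightarrow\cH_X^{\otimes k}\otimes\cH_Y^{\otimes(k-1)} .
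\]
Here $\Phi_j$ turns the first copy of $\cH_Y$ into the last copy of $\cH_X$. The unit vectors
\[
\phi=v_X^{\otimes k}\otimes v_Y^{\otimes(k-1)},\qquad \psi=v_X^{\otimes(k-1)}\otimes v_Y^{\otimes k}
\]
satisfy $\ip\phi{A_j\psi}=f_j(v)$.

Let $J_l$ map $w\in\R^{d_l}$ to the symmetrization of $v_l^{\otimes(k-1)}\otimes w$. A fraction $1/k$ of all permutations fixes the last position, so
\[
J_l^{\mathsf T}J_l=k^{-1}I+(1-k^{-1})v_lv_l^{\mathsf T}\preceq k^{-1}I+v_lv_l^{\mathsf T}.
\]
Taking the tensor product over $l\in X$ and expanding it gives
\[
\nrm{A_j\psi}^2\le\Big\langle\Phi_jv_Y,\ \bigotimes_{l\in X}\big(k^{-1}I+v_lv_l^{\mathsf T}\big)\,\Phi_jv_Y\Big\rangle=\sum_{S\subseteq X}\nrm{D_Sf_j(v)}^2 .
\]
In the same way, $\nrm{A_j^{\mathsf T}\phi}^2\le\sum_{S\subseteq Y}\nrm{D_Sf_j(v)}^2$.

\emph{Step 3: the matrix inequality.} Let
\[
H_j=\begin{pmatrix}0&A_j\\A_j^{\mathsf T}&0\end{pmatrix},\qquad\chi=\frac1{\sqrt2}\begin{pmatrix}\phi\\\psi\end{pmatrix}.
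\]
The matrices $H_j$ do not depend on $v$, and their size is $M\le2\bar d^{\,Nk}$. By Step 2, $\ip\chi{H_j\chi}=f_j(v)$ and $\sum_j\nrm{H_j\chi}^2\le V(v)$. Every symmetric $H$ satisfies $e^{\ip\chi{H\chi}}\le\Tr e^H$. So if $G$ denotes the supremum in the statement, \eqref{eq:lieb} gives
\[
\E\exp\big(tG-t^2\nu^2/2\big)\le M .
\]
Take $t=\sqrt{\log M}/\nu$. Jensen's inequality gives the bound in expectation, and Markov's inequality gives the bound in probability.
\end{proof}

From now on, implied constants may depend on $r$. Fix an integer $1\le k\le d$ and put
\[
m=\lfloor r/2\rfloor,\qquad\ell=\log d,\qquad\gamma=\frac{d^{m-1}}{k^m},\qquad a^2=\sigma_0^2+\gamma\sigma_1^2 .
\]
Since $k\le d$, we have $k^{-q}d^{q-1}\le\gamma$ for $1\le q\le m$. With Lemma~\ref{lem:basic} this gives
\begin{equation}\label{eq:gamma}
k^{-q}\sigma_q^2\le\gamma\sigma_1^2\quad(1\le q\le m),\qquad\sigma_1^2\le ka^2 .
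\end{equation}

If $r=2m$, split the slots into two sides of size $m$. Then $V\lesssim a^2$ on $\B^r$, and Proposition~\ref{prop:lift} gives $\E\inj T\lesssim a\sqrt{k\ell}$. Since $k\gamma=(d/k)^{(r-2)/2}$, this is \eqref{eq:tradeoff} for even $r$.

\subsection{Correcting the Gaussian Series}\label{sec:correct}

Now let $r=2m+1$. Split the first $2m$ slots into $X=\{1,\dots,m\}$ and $Y=\{m+1,\dots,2m\}$. Until further notice, $\cS$ refers to this splitting. For $x=(x_1,\dots,x_{2m})$ put
\[
P_j(x)=T_j[x_1,\dots,x_{2m},\cdot]\in\R^d,\qquad P^h=\sum_jh_jP_j ,
\]
so that $\inj{T^h}=\sup_{x\in\B^{2m}}\nrm{P^h(x)}$. The tensor $D_SP_j(x)$ has the slots in $S$ and one \emph{output slot}. For any tensor $Z$ with an output slot, $Zz$ denotes the contraction of that slot with $z\in\R^d$. Set
\[
b^2=\max_{0\le q\le m}k^{-q}\sigma_{q+1}^2 .
\]
For $x\in\B^{2m}$, $z\in\R^d$ and $S\in\cS$, the definitions and \eqref{eq:gamma} give
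\begin{align}
\sum_j\nrm{D_SP_j(x)}^2&\le b^2,\label{eq:frob}\\
\sum_j\nrm{D_SP_j(x)z}^2&\le\begin{cases}\sigma_0^2\nrm z^2&\text{if }S=\emptyset,\\ \gamma\sigma_1^2\nrm z^2&\text{if }S\ne\emptyset.\end{cases}\label{eq:dir}
\end{align}

\begin{defn}[Correction]
Let $\eta=(\eta_{j,U})_{j\in[n],\,U\in\cS}$ with $\eta_{j,U}\in(\R^d)^{\otimes U}$; for $U=\emptyset$ this is a scalar. Define the $\R^d$-valued functions
\[
R(x,\eta)=\sum_j\sum_{U\in\cS}\ip{\eta_{j,U}}{D_UP_j(x)},\qquad W^h(x,\eta)=P^h(x)-R(x,\eta),
\]
where the bracket contracts the slots in $U$. The operators $D_S$ with $S\in\cS$ act on $x$ and leave $\eta$ fixed.
\end{defn}

Pair $R(x,\eta)$ with a unit vector $z$, and apply Cauchy--Schwarz and \eqref{eq:dir}. This shows that
\begin{equation}\label{eq:Rsmall}
\nrm{R(x,\eta)}\lesssim a\nrm\eta\qquad\text{for all }x\in\B^{2m}\text{ and all }\eta .
\end{equation}

For a standard Gaussian vector $h$ and a \emph{fixed} $x$, we have $\E\nrm{D_SP^h(x)}^2\le b^2$. The next lemma shows that after a correction this size is essentially achieved at every $x$.

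\begin{lemma}[Correction lemma]\label{lem:correct}
There is a constant $C_0=C_0(r)\ge1$ with the following property. Put $\kappa=\sqrt{C_0k\ell}$, and let $h\in\R^n$ be a standard Gaussian vector. With probability at least $0.99$, for every $x\in\B^{2m}$ there is an $\eta$ such that
\begin{equation}\label{eq:adm}
\nrm\eta\le\kappa\qquad\text{and}\qquad\sum_{S\in\cS}\nrm{D_SW^h(x,\eta)}^2\le C_0\,\ell\,b^2 .
\end{equation}
\end{lemma}

\begin{proof}
Introduce dual variables $\Lambda=(\Lambda_S)_{S\in\cS}$, where $\Lambda_S\in(\R^d)^{\otimes S}\otimes\R^d$, and put
\[
F_j(x,\Lambda)=\sum_{S\in\cS}\ip{D_SP_j(x)}{\Lambda_S},\qquad
\mathcal A_x\Lambda=\big(D_UF_j(x,\Lambda)\big)_{j\in[n],\,U\in\cS}.
\]
For each $x$, the map $\mathcal A_x$ is linear. Group $\Lambda$ into two vector variables: $\Lambda^X$ holds the components with $S\subseteq X$, including $S=\emptyset$, and $\Lambda^Y$ holds the others. Then $F_j$ is multi-affine in $x_1,\dots,x_{2m},\Lambda^X,\Lambda^Y$. We apply Proposition~\ref{prop:lift} with sides $X\cup\{\Lambda^X\}$ and $Y\cup\{\Lambda^Y\}$, on the set
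\[
K=\Big\{(x,\Lambda):\ x\in\B^{2m},\ \ \nrm\Lambda^2+\frac k{b^2}\nrm{\mathcal A_x\Lambda}^2\le1\Big\}.
\]

The terms of $V$ that differentiate only in $x$ add up to $\nrm{\mathcal A_x\Lambda}^2$, which is at most $b^2/k$ on $K$. The term that differentiates in $\Lambda^X$ and in a set $U\subseteq X$ equals
\[
\frac1k\sum_j\sum_{S\subseteq X\setminus U}\nrm{D_{S\cup U}P_j(x)}^2 .
\]
Here $S\cup U\in\cS$, so this is $\lesssim b^2/k$ by \eqref{eq:frob}. The side $Y$ is treated in the same way. Thus $V\lesssim b^2/k$ on $K$. All variables have dimension at most $d^{O(r)}$. So for a suitable $C_0$, with probability at least $0.99$,
\begin{equation}\label{eq:uniform}
\sup_{(x,\Lambda)\in K}\sum_jh_jF_j(x,\Lambda)\le\sqrt{C_0\ell}\;b .
\end{equation}

Assume \eqref{eq:uniform} and fix $x$. The fiber of $K$ over $x$ is the unit ball of the inner product
\[
\ip\Lambda{\Lambda'}+kb^{-2}\ip{\mathcal A_x\Lambda}{\mathcal A_x\Lambda'} .
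\]
Let $w=(w_S)_{S\in\cS}$ represent the functional $\Lambda\mapsto\sum_jh_jF_j(x,\Lambda)$ in this inner product, and put $\eta=kb^{-2}\mathcal A_xw$. Then
\begin{equation}\label{eq:riesz}
\sum_jh_jF_j(x,\Lambda)=\ip w\Lambda+\ip\eta{\mathcal A_x\Lambda}\quad\text{for all }\Lambda,
\qquad\nrm w^2+\frac{b^2}k\nrm\eta^2\le C_0\ell b^2 .
\end{equation}
Since $D_S$ and $D_U$ commute,
\[
\sum_jh_jF_j(x,\Lambda)=\sum_{S\in\cS}\ip{D_SP^h(x)}{\Lambda_S},\qquad
\ip\eta{\mathcal A_x\Lambda}=\sum_{S\in\cS}\ip{D_SR(x,\eta)}{\Lambda_S}.
\]
Comparing coefficients in \eqref{eq:riesz} gives $w_S=D_SW^h(x,\eta)$ for every $S\in\cS$. Both inequalities in \eqref{eq:adm} now follow from \eqref{eq:riesz}.
\end{proof}

\subsection{Tensors of Odd Order}\label{sec:odd}

Call a pair $(x,\eta)$ \emph{admissible} for $h$ if $x\in\B^{2m}$ and \eqref{eq:adm} holds. We first bound the corrected, decoupled square uniformly over admissible pairs.

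\begin{lemma}\label{lem:square}
Fix $h\in\R^n$ and put $\Omega=\inj{T^h}+\kappa a$. Let $u\in\R^n$ be a standard Gaussian vector. With probability at least $0.99$, every pair $(x,\eta)$ that is admissible for $h$ satisfies
\[
\ip{P^u(x)}{W^h(x,\eta)}\lesssim\ell\sqrt{k\gamma}\,\sigma_1b+\kappa a\,\Omega .
\]
\end{lemma}

\begin{proof}
We may assume that an admissible pair exists. Write $\eta=\kappa\xi$, and group $\xi$ into two vector variables: $\xi^X$ holds the components with $U\subseteq X$, and $\xi^Y$ holds the others. Let $x'$ be a second set of $2m$ variables, with sides $X'$ and $Y'$. The functions
\[
Q_i(x,x',\xi)=\ip{P_i(x)}{W^h(x',\kappa\xi)},\qquad i\in[n],
\]
are multi-affine in $4m+2$ vector variables. Since $n\le d^r$, each variable has dimension at most $d^{O(r)}$. We use the sides $X\cup X'\cup\{\xi^X\}$ and $Y\cup Y'\cup\{\xi^Y\}$, and the set $K$ of all points $(x,x,\eta/\kappa)$ with $(x,\eta)$ admissible. We claim that on $K$,
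\begin{equation}\label{eq:Vclaim}
V\lesssim\ell\gamma\sigma_1^2b^2+a^2\Omega^2 .
\end{equation}
Proposition~\ref{prop:lift} then proves the lemma, because $\sum_iu_iQ_i(x,x,\eta/\kappa)=\ip{P^u(x)}{W^h(x,\eta)}$.

Fix a point of $K$. Each scaled derivative of $Q_i$ that occurs in $V$ is the contraction, along the output slot, of two tensors. The first is $D_SP_i(x)$ for some $S\in\cS$. The second is a scaled derivative $Z$ of $W^h(x',\kappa\xi)$, which does not depend on $i$. There are $O_r(1)$ choices of $(S,Z)$, and $Z$ has one of three forms.
\begin{enumerate}
\item[(A)] $Z=W^h(x,\eta)$.
\item[(B)] $Z=D_{S'}W^h(x,\eta)$ with $\emptyset\ne S'\in\cS$.
\item[(C)] $Z=-\kappa k^{-1/2}\big(D_{U\cup S'}P_j(x)\big)_{j,U}$, padded with zeros. This arises by differentiating in $\xi^X$ or $\xi^Y$, and in a set $S'$ on the same side. The sets $U$ lie on that side and are disjoint from $S'$, so $U\cup S'\in\cS$.
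\end{enumerate}
In all three cases $\nrm Z^2\lesssim\ell b^2$. For (A) and (B) this is admissibility. For (C) it follows from \eqref{eq:frob} and $\kappa^2/k=C_0\ell$.

\emph{Terms with $S\ne\emptyset$.} Apply \eqref{eq:dir} to each fiber of $Z$ along its output slot, and sum over the fibers. After summing over $i$, the term is at most
\[
\gamma\sigma_1^2\nrm Z^2\lesssim\ell\gamma\sigma_1^2b^2 .
\]

\emph{Terms with $S=\emptyset$.} These are of the form $\sum_i\nrm{ZP_i(x)}^2$. We use $\sum_i\nrm{P_i(x)}^2\le\sigma_1^2$ and the following consequence of \eqref{eq:Rsmall}:
\begin{equation}\label{eq:Wbound}
\nrm{W^h(y,\eta')}\lesssim\Omega\qquad\text{whenever }y\in\B^{2m}\text{ and }\nrm{\eta'}\le\kappa .
\end{equation}

In case (A), \eqref{eq:dir} and \eqref{eq:Wbound} bound the term by $\sigma_0^2\nrm Z^2\lesssim a^2\Omega^2$.

In case (B), fill the slots $S'$ of $\partial_{S'}W^h(x,\eta)$ with vectors of $\B$. The result is $W^h(y,\eta')$. Here $y$ is obtained from $x$ by substituting those vectors, and $\eta'$ is obtained from $\eta$ by setting $\eta_{j,U}=0$ whenever $U$ meets $S'$. By \eqref{eq:Wbound}, for every $z$ the tensor $\partial_{S'}W^h(x,\eta)z$ has injective norm $\lesssim\Omega\nrm z$. Its order is $|S'|\le m$, so Lemma~\ref{lem:basic} gives
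\[
\nrm{Zz}^2\lesssim k^{-|S'|}d^{|S'|-1}\Omega^2\nrm z^2\le\gamma\Omega^2\nrm z^2 .
\]
The term is therefore $\lesssim\gamma\sigma_1^2\Omega^2\le a^2\Omega^2$.

In case (C), \eqref{eq:dir} gives $\nrm{Zz}^2\lesssim\ell a^2\nrm z^2$. By \eqref{eq:gamma}, the term is $\lesssim\ell a^2\sigma_1^2\le\ell ka^4\le a^2\Omega^2$.

This proves \eqref{eq:Vclaim}.
\end{proof}

\begin{prop}\label{prop:odd}
For $r=2m+1$ and every integer $1\le k\le d$,
\[
\big(\E\inj T\big)^2\lesssim\ell\,\big(ka^2+\sqrt{k\gamma}\,\sigma_1b\big).
\]
\end{prop}

\begin{proof}
Write $L=\E\inj T$, and let $\Theta^2$ denote the right-hand side. Let $g$ and $g'$ be independent standard Gaussian vectors in $\R^n$. Then
\[
u=\frac{g+g'}{\sqrt2},\qquad h=\frac{g-g'}{\sqrt2}
\]
are also independent standard Gaussian vectors. Choose $x^*\in\B^{2m}$, as a measurable function of $g$, with $\nrm{P^g(x^*)}=\inj{T^g}$. By linearity,
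\begin{equation}\label{eq:decouple}
\inj{T^g}^2=\nrm{P^{g'}(x^*)}^2+2\ip{P^u(x^*)}{P^h(x^*)} .
\end{equation}

Each of the following six events has probability at least $0.99$.
\begin{enumerate}
\item $\inj{T^g}\ge L-10\sigma_0$, by \eqref{eq:poincare} and Chebyshev's inequality.
\item $\nrm{P^{g'}(x^*)}^2\le100\sigma_1^2$, by Markov's inequality, since $x^*$ is independent of $g'$.
\item $\inj{T^u}\le100L$, by Markov's inequality.
\item $\inj{T^h}\le100L$, likewise.
\item The conclusion of Lemma~\ref{lem:correct} holds for $h$.
\item The conclusion of Lemma~\ref{lem:square} holds for $(h,u)$. Here we condition on $h$ and use that $u$ is independent of it.
\end{enumerate}
Fix an outcome in their intersection, and choose $\eta$ so that $(x^*,\eta)$ is admissible for $h$. The last two events are uniform in $x$, so the dependence of $x^*$ on $u$ and $h$ causes no difficulty. Lemma~\ref{lem:square} and \eqref{eq:Rsmall} give
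\begin{align*}
\ip{P^u(x^*)}{P^h(x^*)}&=\ip{P^u(x^*)}{W^h(x^*,\eta)}+\ip{P^u(x^*)}{R(x^*,\eta)}\\
&\lesssim\ell\sqrt{k\gamma}\,\sigma_1b+\kappa a\,(L+\kappa a)+L\kappa a\\
&\lesssim\Theta^2+\Theta L ,
\end{align*}
since $\kappa a\lesssim\Theta$. By \eqref{eq:gamma} we also have $\sigma_0\le\sigma_1\lesssim\Theta$. Substituting in \eqref{eq:decouple} yields $L^2\lesssim\Theta^2+\Theta L$, and hence $L\lesssim\Theta$.
\end{proof}

\subsection{Proofs of the Theorems}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Inequality \eqref{eq:tradeoff} was proved for even $r$ in Section~\ref{sec:lift}. Let $r=2m+1$. By Lemma~\ref{lem:basic}, $b^2\le(d/k)^m\sigma_1^2$. Since $k\gamma=(d/k)^{m-1}$, we get
\[
ka^2+\sqrt{k\gamma}\,\sigma_1b\le k\sigma_0^2+2(d/k)^{m-\frac12}\sigma_1^2 .
\]
As $m-\frac12=\frac{r-2}2$, Proposition~\ref{prop:odd} gives \eqref{eq:tradeoff}.

For either parity, put $k_0=d^{1-2/r}(\sigma_1/\sigma_0)^{4/r}$. By Lemma~\ref{lem:basic}, $1\le k_0\le d$. At $k_0$, both terms in the parentheses of \eqref{eq:tradeoff} equal $\sigma_1^{2/r}(\sqrt d\,\sigma_0)^{1-2/r}$. Taking $k=\lceil k_0\rceil\le2k_0$ proves \eqref{eq:main}.
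\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Here $m=1$, $\gamma=1/k$ and $b\le\sigma_1+\sigma_2/\sqrt k$. Proposition~\ref{prop:odd} gives
\[
\big(\E\inj T\big)^2\lesssim\log d\,\Big(k\sigma_0^2+\sigma_1^2+\frac{\sigma_1\sigma_2}{\sqrt k}\Big).
\]
Take $k=\lceil(\sigma_1\sigma_2/\sigma_0^2)^{2/3}\rceil$, which lies in $[1,d]$ by Lemma~\ref{lem:basic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Write $g_j=\eps_j|g_j|$, and apply Jensen's inequality to the magnitudes. With \eqref{eq:poincare} this gives
\[
\E\Big\lVert\sum_j\eps_jT_j\Big\rVert_{\mathcal I}^2\le\frac\pi2\,\E\inj T^2\le\frac\pi2\Big(\big(\E\inj T\big)^2+\sigma_0^2\Big).
\]
Now apply \eqref{eq:main} and $\sigma_0^2\le\sigma_1^2\le\sum_j\inj{T_j}^2$.
\end{proof}

\section{Open Problems and Further Related Directions}\label{sec:open}

\subsection{Odd Orders Beyond the Euclidean Norm}

Our argument for odd $r$ does not give \eqref{eq:conj} when $p>2$. It uses \eqref{eq:dir} in every Euclidean direction $z$ of the output slot. For a tensor that is bounded on $\ell_p$, the derivatives can be concentrated on a small set of output coordinates, and this set can vary with $x$. We do not know how to discard those coordinates at the cost allowed by Proposition~\ref{prop:lift}.

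\subsection{The Exponent in the Euclidean Case}

We do not know whether the exponent $1/2-1/r$ in Theorem~\ref{thm:type} can be lowered for any $r\ge3$. For i.i.d.\ entries, the second term of \eqref{eq:tradeoff} is $\sqrt d\,(d/k)^{(r-2)/4}$. Up to logarithms, this is the value certified at level $k$ by the spectral methods of \cite{BGL17,WEM19}. We therefore expect that a polynomial improvement needs an argument of a different kind. Finally, our proof rests on the trace inequality \eqref{eq:lieb}. It does not provide the purely geometric proof of \eqref{eq:nck} that is asked for in \cite{BGJ24}.

\begin{thebibliography}{AGKM23}

\bibitem[Ade25]{Ade25}
I.~Aden-Ali. On the injective norm of sums of random tensors and the moments of Gaussian chaoses. arXiv:2503.10580, 2025.

\bibitem[AGKM23]{AGKM23}
O.~Alrabiah, V.~Guruswami, P.~K.~Kothari and P.~Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. \emph{STOC}, 2023.

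\bibitem[BDL+26]{BDL26}
A.~S.~Bandeira, D.~Dmitriev, K.~Lucca, P.~Nizi\'c-Nikolac and A.~R\"odder. Randomstrasse101: Open problems of 2025. arXiv:2603.29571, 2026.

\bibitem[BGJ+24]{BGJ24}
A.~S.~Bandeira, S.~Gopi, H.~Jiang, K.~Lucca and T.~Rothvoss. A geometric perspective on the injective norm of sums of random tensors. arXiv:2411.10633, 2024. Conference version in \emph{STOC}, 2025.

\bibitem[BGL17]{BGL17}
V.~Bhattiprolu, V.~Guruswami and E.~Lee. Sum-of-squares certificates for maxima of random tensors on the sphere. \emph{APPROX/RANDOM}, 2017.

\bibitem[BHKL24]{BHKL24}
A.~Basu, J.-T.~Hsieh, P.~K.~Kothari and A.~D.~Lin. Improved lower bounds for all odd-query locally decodable codes. Preprint, 2024.

\bibitem[BNR12]{BNR12}
J.~Bri\"et, A.~Naor and O.~Regev. Locally decodable codes and the failure of cotype for projective tensor products. \emph{Electron. Res. Announc. Math. Sci.} 19, 2012.

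\bibitem[Boe24]{Boe24}
M.~T.~Boedihardjo. Injective norm of random tensors with independent entries. arXiv:2412.21193, 2024.

\bibitem[CGL07]{CGL07}
A.~Coja-Oghlan, A.~Goerdt and A.~Lanka. Strong refutation heuristics for random $k$-SAT. \emph{Combin. Probab. Comput.} 16, 2007.

\bibitem[DW26]{DW26}
G.~Dai and K.~Wang. Sharp injective norm bounds for inhomogeneous Gaussian tensors and sparse extensions. arXiv:2611.02813, 2026.

\bibitem[GKM22]{GKM22}
V.~Guruswami, P.~K.~Kothari and P.~Manohar. Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random. \emph{STOC}, 2022.

\bibitem[Has20]{Has20}
M.~B.~Hastings. Classical and quantum algorithms for tensor principal component analysis. \emph{Quantum} 4, 2020.

\bibitem[JM24]{JM24}
O.~Janzer and P.~Manohar. A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs. arXiv:2411.14276, 2024.

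\bibitem[KW04]{KW04}
I.~Kerenidis and R.~de~Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. \emph{J. Comput. System Sci.} 69, 2004.

\bibitem[Lat06]{Lat06}
R.~Lata{\l}a. Estimates of moments and tails of Gaussian chaoses. \emph{Ann. Probab.} 34, 2006.

\bibitem[LPP91]{LPP91}
F.~Lust-Piquard and G.~Pisier. Non commutative Khintchine and Paley inequalities. \emph{Ark. Mat.} 29, 1991.

\bibitem[Tro12]{Tro12}
J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.

\bibitem[WEM19]{WEM19}
A.~S.~Wein, A.~El~Alaoui and C.~Moore. The Kikuchi hierarchy and tensor PCA. \emph{FOCS}, 2019.

\end{thebibliography}

\end{document}
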